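\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\W}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{AAA}{Theorem A}
\newtheorem*{BBB}{Theorem B}
\newtheorem*{CCC}{Theorem C}
\numberwithin{equation}{section}

\title{Singular Bernoulli cones of disk and ring type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification. Primary 35R35, 35B25, 35N25.\\
Keywords: One-phase problem, singular perturbation, homogeneous solutions, spherical Bernstein problem.}

\begin{document}

\begin{abstract}
A homogeneous solution of the one-phase Bernoulli problem in $\R^3$, smooth away from the vertex, is flat if its positivity set meets the sphere in a disk, and is the Alt--Caffarelli cone if it meets the sphere in a ring. We show that these Bernstein type theorems fail in every dimension $N\ge4$. For $4\le N\le 7$ we construct infinitely many cones of disk type with an isolated singularity. This is the one-phase counterpart of Hsiang's solution of the spherical Bernstein problem. For every $N\ge4$ we construct infinitely many cones of ring type with an isolated singularity. The examples desingularize cylinders over the unstable axially symmetric cones. The local models are limits of sign-changing solutions of $\Delta u_\e=\beta_\e(u_\e)$, and their non-degeneracy follows from a planar nodal argument.
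\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the singularities of the Bernoulli problem
\begin{equation}\label{bern}
u\ge0,\qquad \Delta u=0\ \text{ in }\{u>0\},\qquad |\na u|=1\ \text{ on }\p\{u>0\}.
\end{equation}
It describes the stationary points of the Alt--Caffarelli functional $\int|\na u|^2+\chi_{\{u>0\}}$, and it is the formal limit as $\e\to0$ of the combustion equation
\begin{equation}\label{pde}\tag{$\mathcal P_\e$}
\Delta u_\e=\beta_\e(u_\e),\qquad \beta_\e(\tau)=\frac1\e\beta\Big(\frac\tau\e\Big).
\end{equation}
We take $\beta$ smooth, positive on $(0,1)$ and zero elsewhere, with $\int\beta=\frac12$.

By the monotonicity formulas of \cite{W} and \cite{K}, singular points are modelled on homogeneous solutions. By a \emph{cone} we mean a nonzero Lipschitz function $u=rg(\sigma)\ge0$ on $\R^N$ which is harmonic where it is positive and is stationary under domain variations. Its \emph{link} is the closure of $\{g>0\}\subset\Sp^{N-1}$. The cone is \emph{regular} if $\{g>0\}$ is a smooth domain, in which case
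\begin{equation}\label{sphere}
\Delta_{\Sp^{N-1}}g+(N-1)g=0\ \text{ in }\{g>0\},\qquad |\na g|=1\ \text{ on }\p\{g>0\}.
\end{equation}
The basic examples are the half-plane solution $x_1^+$, whose link is a ball, and the axially symmetric Alt--Caffarelli cone $U_N$, whose link is $\Sp^{N-2}\times[0,1]$.

In $\R^3$ topology alone characterizes these two examples. Karakhanyan \cite[Theorem C]{K} formulated this for blow-ups of limits of \eqref{pde}, viewing $g$ as the support function of a capillary minimal surface in a ball. The disk case then rests on Nitsche's theorem \cite{Ni}; see also \cite{EM}. A proof of the ring case for all regular cones was recently given by Parise and Zhu \cite{PZ}. The minimal surface is available only when $N=3$, and one wants to know whether the rigidity survives without it. For disks this is the one-phase form of Chern's spherical Bernstein problem.

Our main result gives a negative answer.

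\begin{AAA}
Let $4\le N\le7$. There are infinitely many pairwise non-congruent regular cones in $\R^N$ for which both the link and $\{g=0\}$ are diffeomorphic to the closed $(N-1)$-ball.

Consequently, for every $N\ge4$ there is a non-flat cone in $\R^N$ whose positivity set is the image of a half-space under a homogeneous bi-Lipschitz homeomorphism of $\R^N$. Its link is homeomorphic to a ball, and its free boundary is analytic outside a subspace of dimension $\max(N-7,0)$.
\end{AAA}

Thus, from $\R^4$ on, a singular point of a stationary free boundary need not be visible in the topology of the two phases. In particular, Caffarelli's theorem that Lipschitz free boundaries are smooth \cite{C87} does not extend to bi-Lipschitz images of a hyperplane.

For rings we obtain regular examples in all dimensions.

\begin{BBB}
For every $N\ge4$ there are infinitely many pairwise non-congruent regular cones in $\R^N$ whose link is diffeomorphic to $\Sp^{N-2}\times[0,1]$.
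\end{BBB}

The same construction shows that the cones with product links are not determined by their topology either.

\begin{CCC}
Let $3\le n\le6$ and $N>n$. There are infinitely many pairwise non-congruent regular cones in $\R^N$ whose link is diffeomorphic to $\Sp^{n-2}\times\overline B{}^{N-n+1}$. In particular, infinitely many non-congruent solid tori in $\Sp^3$ carry a solution of \eqref{sphere}.
\end{CCC}

In each theorem the regular cones form a sequence converging to a cylinder $(x,z)\mapsto U_n(x)$, and the curvature of the boundary of the link is unbounded along the sequence. So for $N\ge4$ the regular cones of a fixed topological type need not form a smoothly compact family.

Two questions remain open. For $N\ge8$ our cones of disk type are products, and we do not know whether regular ones exist. Also, \eqref{pde} enters only in the construction of the local models. The cones are stationary points, and weak solutions in the sense of \cite{AC}, but we do not prove that they are limits of \eqref{pde} near the vertex.

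\subsection*{Related works}
The cone $U_3$ appears in \cite{AC}. The cone $U_n$ is unstable for $n\le6$ \cite{CJK,JS}, while $U_7$ is minimizing \cite{DJ}. Further regular cones were found by Hong \cite{Ho}, by Hines, Kolesar and McGrath \cite{HKM} in $\R^3$ and $\R^4$, and by Firester, Tsiamis and Zhao \cite{FTZ} from isoparametric foliations; see the survey \cite{FR}. As far as we know, the half-plane solution was the only known cone of disk type, and $U_N$ the only known regular cone of ring type. Ruiz, Sicbaldi and Wu \cite{RSW} found non-round contractible domains in spheres for a semilinear overdetermined problem. Their method is bifurcation, whereas \eqref{sphere} has no free parameter.

The geometric idea comes from Hsiang \cite{Hs}. He found non-equatorial minimal hyperspheres in low dimensions near the suspension of an unstable minimal cone, using the oscillation of an ordinary differential equation. See \cite{To,Odd} for higher dimensions. Matching along oscillating tails is also familiar for radial supercritical equations, see for instance \cite{CRS}.

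Here symmetry does not reduce the problem to an ordinary differential equation. The cone has infinitely many symmetric modes, and we need both the existence and the non-degeneracy of its smoothings. The smoothings of \cite{DJS} require a minimizing cone, while ours must be unstable. We obtain them from \eqref{pde}, a regularization which Liu, Wang and Wei \cite{LWW} used to construct catenoid type solutions. The non-degeneracy proof uses planar nodal domains, in the spirit of Frank and Lenzmann \cite{FL}. For general results on convergence to a regular cone see \cite{ERZ}.

\smallskip
Section 2 fixes the notation, and Section 3 treats the linearization at $U_n$. In Section 4 we construct two entire solutions asymptotic to $U_n$. In one of them a neck joins the two halves of the zero set, and in the other a gap separates them. Section 5 proves their non-degeneracy. In Section 6 we glue them into the cylinder and reduce the problem to at most two equations. Theorem A, proved in Section 7, uses a neck at one singular ray and a gap at the other. Theorems B and C are proved in Section 8. The Appendix states the known results that we use.

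\section{Notation}
From now on $3\le n\le6$ and
\[
m=n-2,\qquad \mu=\frac m2,\qquad b=-\mu+\frac14,\qquad b'=-\mu-\frac14=2-n-b.
\]
We write $x=(x',t)\in\R^{n-1}\times\R$, $r=|x|$, $s=|x'|=r\cos\theta$ and $t=r\sin\theta$. A function is \emph{symmetric} if it depends on $x$ only through $s$ and $|t|$. It is \emph{monotone} if it is symmetric, nondecreasing in $s$ and nonincreasing in $|t|$. On a smooth free boundary, $\nu$ is the unit normal pointing into the positivity set.

Fix $\alpha\in(0,1)$. For a domain $D$ with a weight $\rho>0$ put
\[
\|f\|_{C^{l,\alpha}_a}=\sup_{x\in D}\rho(x)^{-a}\,\|f(x+\rho(x)\,\cdot\,)\|_{C^{l,\alpha}},
\]
where the last norm is taken over the part of $B_{1/2}$ on which the function is defined. We use the spaces of symmetric functions
\[
X_a=C^{2,\alpha}_a(\overline D),\qquad Y_a=C^{0,\alpha}_{a-2}(\overline D)\times C^{1,\alpha}_{a-1}(\p D).
\]
The weight is $\rho=r$ on a cone and $\rho=(1+r^2)^{1/2}$ on a smooth unbounded domain.

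\section{The Alt--Caffarelli cone and its linearization}
Let $g$ be an even solution of $g''-m\tan\theta\,g'+(n-1)g=0$ with $g(0)>0$. Since $\sin\theta$ is another solution,
\[
(g/\sin\theta)'=-g(0)\sin^{-2}\theta\cos^{-m}\theta .
\]
Hence $g$ has exactly one zero $\theta_0$ in $(0,\pi/2)$. We normalize $g'(\theta_0)=-1$ and set $U=U_n=rg(\theta)^+$. The Lebesgue density of $\{U>0\}=\{|\theta|<\theta_0\}$ at the origin is denoted by $\Theta\in(0,1)$.

\subsection{Deformations}
We describe a function and its domain by a single unknown; a device of this kind is used in \cite{FMW}. Let $w$ be smooth on $\overline D$, with $w=0$ and $|\na_xw|^2\ge\frac12$ on $\p D$. Fix a smooth function $\varpi$ on $[0,\infty)$ with $\varpi(\tau)=1/\tau$ for $\tau\ge\frac12$, and let $V=\varpi(|\na_xw|^2)\na_xw$. (In Section 6, $w$ depends on further variables $z$, and $V$ has no $z$-component.) For small $\varphi$ define $w[\varphi]$ on $\Psi(\overline D)$ by
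\[
\Psi=\mathrm{id}-\varphi V,\qquad w[\varphi]\circ\Psi=w+\varphi\,(1-V\cdot\na w).
\]
It vanishes on $\Psi(\p D)$. The remaining equations in \eqref{bern} read $F_w(\varphi)=0$, where
\[
F_w(\varphi)=\Big((\Delta w[\varphi])\circ\Psi,\ \tfrac12\big(|\na w[\varphi]|^2-1\big)\circ\Psi\big|_{\p D}\Big).
\]
Since $\frac d{d\tau}w[\tau\varphi]=\varphi$ at $\tau=0$, we have $F_w(\varphi)=F_w(0)+L_w\varphi+Q_w(\varphi)$, with $Q_w$ at least quadratic and
\begin{equation}\label{lin}
L_w\varphi=\big(\Delta\varphi-\varphi\,V\cdot\na\Delta w,\ \na w\cdot\na\varphi-\tfrac12\varphi\,V\cdot\na|\na w|^2\big).
\end{equation}
If $w$ solves \eqref{bern}, then $L_w\varphi=(\Delta\varphi,\ \varphi_\nu-w_{\nu\nu}\varphi)$. Solutions of $L_w\varphi=0$ are called \emph{Jacobi fields}.

Suppose that $|D^lw|\le C_l\rho^{1-l}$ for all $l\ge1$. After rescaling by $\rho$, the operator $F_w$ is a smooth function of $(\varphi,D\varphi,D^2\varphi)$ with uniform bounds, and its boundary part does not involve $D^2\varphi$. So for $\varphi,\tilde\varphi$ small in $X_1$ there is a linear differential operator $E$ such that, for each $a$,
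\begin{equation}\label{quad}
Q_w(\varphi)-Q_w(\tilde\varphi)=E(\varphi-\tilde\varphi),\qquad
\|E\|_{X_a\to Y_a}\le C_a\big(\|\varphi\|_{X_1}+\|\tilde\varphi\|_{X_1}\big).
\end{equation}
The same estimate holds locally, on each ball $B_{\rho(x)/2}(x)$.

\subsection{The spectrum}
The function $r^\gamma\psi(\theta)$ is a symmetric Jacobi field of $U$ exactly when $\psi$ is even and, with $\lambda=\gamma(\gamma+m)$,
\[
-\psi''+m\tan\theta\,\psi'=\lambda\psi,\qquad \psi'(\theta_0)=m\tan\theta_0\,\psi(\theta_0).
\]
Let $\lambda_1<\lambda_2<\dots$ be the eigenvalues of this problem and $\psi_1>0,\psi_2,\dots$ the eigenfunctions. The first inequality below is the known instability of $U$.

\begin{lem}\label{spec}
We have $\lambda_1<-\mu^2$ and $\lambda_2>n-1$. Hence the only exponents with $1-n\le\Re\gamma\le1$ are $\gamma_*$ and $\overline{\gamma_*}$, where
\[
\gamma_*=-\mu+i\omega,\qquad \omega=\sqrt{-\lambda_1-\mu^2}>0 .
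\]
\end{lem}

\begin{proof}
The function $f=\cos^{-m}\theta$ satisfies the boundary condition, and $-f''+m\tan\theta f'=-mf/\cos^2\theta$. Its Rayleigh quotient is therefore less than $-m$, and $-m\le-\mu^2$ because $m\le4$. The function $\psi_2$ has one zero $\theta_1$ in $(0,\theta_0)$. So $\lambda_2$ is the first Dirichlet eigenvalue of the band $\{|\theta|<\theta_1\}$, which exceeds the eigenvalue $n-1$ of the band $\{|\theta|<\theta_0\}$.
\end{proof}

\section{Two smoothings of the cone}
The aim of this section is the following.

\begin{prop}\label{models}
There are two monotone Lipschitz solutions $v$ of \eqref{bern} in $\R^n$, with analytic free boundary, such that $v(Rx)/R\to U$ as $R\to\infty$:
\begin{itemize}
\item a \emph{neck}, for which $\{v=0\}\cap\{t=0\}$ is a closed ball of radius $s_0>0$;
\item a \emph{gap}, for which $v>0$ on $\{t=0\}$.
\end{itemize}
For each of them $v=U[\varphi_v]$ outside a compact set, and for some $A\in\mathbb C$
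\begin{equation}\label{tail}
\varphi_v=\Re(Ar^{\gamma_*})\,\psi_1(\theta)+O(r^{b'}),
\end{equation}
with the corresponding estimates for all derivatives.
\end{prop}

\subsection{Monotone limits}
Let $\mathcal B(\tau)=2\int_0^\tau\beta$. We call $(u,\chi)$ a \emph{limit pair} if, for some solutions of \eqref{pde} with $\e\to0$, we have $u_\e\to u$ locally uniformly and $\mathcal B(u_\e/\e)\to\chi$ in $L^1_{loc}$. The function $u$ may change sign. The pair is \emph{monotone} if the $u_\e$ are monotone.

Clearly $\chi=1$ on $\{u>0\}$ and $\chi=0$ on $\{u<0\}$. Since $\beta_\e(u_\e)$ is bounded in $L^1_{loc}$, the set $\{\tau<u_\e/\e<1-\tau\}$ has locally measure $O(\e)$ for each $\tau>0$. So $\chi\in\{0,1\}$ almost everywhere.

Bounded functions of $(s,t)$ which are monotone in each variable form a compact set in $L^1_{loc}$. Together with Proposition \ref{app-lip} and a diagonal argument, this shows that locally bounded sequences of monotone solutions with $\e\to0$, or of monotone pairs, subconverge to monotone pairs. Likewise, the blow-ups of a monotone pair at a zero of $u$ are limit pairs. In all these limits the gradients converge in $L^2_{loc}$.

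Let $\W(x_0,r)$ be the Weiss energy from Proposition \ref{app-weiss}. Blow-ups, and blow-downs of entire Lipschitz pairs, are homogeneous. Their energy equals the mean of $\chi$ over $B_1$.

We record a consequence of \eqref{domvar}. On a connected open set where $u\equiv0$, the function $\chi$ is a constant. If a smooth hypersurface separates such a set from $\{u>0\}$, then $|\na u|^2$ on the positive side equals one minus this constant. By Hopf's lemma the constant is $0$, and so $|\na u|=1$.

\begin{lem}\label{three}
A homogeneous monotone pair is $(0,0)$, $(U,\chi_{\{U>0\}})$ or $(0,1)$. Their energies are $0$, $\Theta$ and $1$.
\end{lem}

\begin{proof}
If $u\le0$, then $u\equiv0$ by subharmonicity, and $\chi$ is constant. Otherwise $\{u>0\}=\{|\theta|<\theta_1\}$ by monotonicity. The equation for the spherical part gives $\theta_1=\theta_0$, and shows that $u$ is a multiple of $U$ in this set. The two remaining caps are smaller than hemispheres, so $u^-=0$. The preceding observation determines the multiple and $\chi$.
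\end{proof}

\subsection{A Neumann problem}
Let $\mathcal C=\{s<1,\ |t|<1\}$. We prescribe the value of the solution at the centre, and leave the flux through the side free.

\begin{lem}\label{box}
For $0<\e\le1$ and $|h|\le1$ there are a constant $a>0$ and a monotone solution $u$ of \eqref{pde} in $\mathcal C$ with
\begin{equation}\label{neu}
u_s=a\ \text{ on }\{s=1\},\qquad u_t=\mp1\ \text{ on }\{t=\pm1\},
\end{equation}
and $u(0)=h$. These solutions are bounded in $L^\infty_{loc}(\mathcal C)$, and in $L^q(\mathcal C)$ for some $q>1$, uniformly in $\e$ and $h$.
\end{lem}

\begin{proof}
Fix $\Lambda>\|\beta_\e'\|_\infty$. Given a continuous monotone $u$, let $\hat u$ solve $(\Lambda-\Delta)\hat u=\Lambda u-\beta_\e(u)$ with the boundary conditions \eqref{neu}. Here $a>0$ is chosen so that the total flux equals $\int_{\mathcal C}\beta_\e(u)$. Then $a\le C(\e)$ and $\int\hat u=\int u$. We can write
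\[
\hat u=\mathcal R\big(u-\Lambda^{-1}\beta_\e(u)\big)+aI_1(s)-I_2(|t|).
\]
Here $\mathcal R=\Lambda(\Lambda-\Delta)^{-1}$ with homogeneous Neumann conditions, and $I_1,I_2$ are increasing radial solutions of $\Delta I=\Lambda I$ in $n-1$ variables and in one variable.

The Neumann heat semigroup of $\mathcal C$ is the product of those of a ball and an interval, and each factor preserves radial monotonicity. Hence $\hat u$ is monotone. The kernel of $\mathcal R$ has mass one and a positive lower bound, so
\[
\osc\hat u\le(1-c)\osc u+C,\qquad c=c(\e)>0,\quad C=C(\e).
\]
Thus the compact map $u\mapsto\hat u-\hat u(0)+h$ preserves the convex set of monotone $u\in C(\overline{\mathcal C})$ with $u(0)=h$ and $\osc u\le C/c$. Schauder's theorem gives a fixed point, and $\int\hat u=\int u$ forces $\hat u=u$. Even reflection of $u+t^2/2$ across $t=\pm1$ shows that $u\in C^2(\overline{\mathcal C})$.

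Next we bound $a$. Let $P$ solve $P'=(1+\mathcal B(P/\e))^{1/2}$ on $\R$. Then $P''=\beta_\e(P)$ and $1\le P'\le\sqrt2$. The function $f=3x_1+s^2-t^2$ satisfies $|\na f|\ge1$ and $\Delta f>0$ in $\mathcal C$. So $P(f+\tau)$ is a strict subsolution of \eqref{pde} for every $\tau\in\R$. For some $\tau$ it touches $u$ from below in $\overline{\mathcal C}$, and the contact cannot be interior. Nor can it lie on $\{|t|=1\}$, where the outer normal derivative of $u-P(f+\tau)$ is $2P'-1>0$. So it lies on $\{s=1\}$, and $a\le5\sqrt2$.

It follows that $\int_{\mathcal C}\beta_\e(u)$ is uniformly bounded. If $M$ is the mean of $u$, the Neumann Green function gives $\|u-M\|_{L^q}\le C$ for $q<n/(n-2)$.

Suppose that $|M|\to\infty$ along a sequence. Then, for a subsequence, $w=u/|M|\to\pm1$ in $L^1$. The functions $w^\pm$ are subharmonic, hence locally uniformly bounded, and $\Delta w=M^{-2}\beta_{\e/|M|}(w)$. By Proposition \ref{app-lip} the convergence is locally uniform, which contradicts $w(0)\to0$. So $M$ is bounded. The local bound follows from the subharmonicity of $u^\pm$.
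\end{proof}

\begin{lem}\label{centre}
Let $(u,\chi)$ be a limit of the solutions in Lemma \ref{box} as $\e\to0$ and $h\to0$. Then $\W(0,0+)=\Theta$.
\end{lem}

\begin{proof}
Let $\xi\ge0$ be smooth and supported near the centre of the top of $\mathcal C$, with $\xi_t=0$ on the top. By \eqref{neu},
\[
\int_{\mathcal C}u_\e\Delta\xi\ge\int_{\{t=1\}}\xi .
\]
The $L^q$ bound lets us pass to the limit. So $u$ does not vanish identically near that point. Monotonicity and the strong maximum principle now give, for $s_1>0$ and $t_1\ge0$,
\begin{equation}\label{neg}
u(s_1,t_1)\le0\quad\Longrightarrow\quad u<0\ \text{ in }\{s<s_1,\ t_1<t<1\}.
\end{equation}
We have $u(0)=0$. By Lemma \ref{three} the blow-up at $0$ is unique, and we must exclude two cases.

Suppose that it is $(0,1)$. Then $\{u<0\}$ has density zero at $0$. Fix $\theta_1\in(\theta_0,\pi/2)$. By \eqref{neg}, $u>0$ in $\{|\theta|\le\theta_1,\ 0<r\le r_1\}$ for some $r_1>0$. The positive homogeneous harmonic function vanishing on the sides of this cone has degree less than one. By comparison, $u$ dominates a positive multiple of it. This contradicts the Lipschitz bound.

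Suppose that it is $(0,0)$. Then $\{u>0\}$ has density zero at $0$. The mean value inequality gives $\sup_{B_r}u^+\le o(1)\sup_{B_{2r}}u^+$, so $u^+$ vanishes to infinite order. Since $u$ is subharmonic and $u(0)=0$, we also have $\int_{B_r}u^-\le\int_{B_r}u^+$. On the other hand, monotonicity gives $u\le0$ in $\{t\ge s\}$ near $0$. By \eqref{neg}, $u^-$ is positive and harmonic in $\{t>s\}$ near $0$. Harnack's inequality then bounds $\int_{B_r}u^-$ from below by a power of $r$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{models}}
For fixed $h$ let $(u^h,\chi^h)$ be a limit as $\e\to0$ of the solutions in Lemma \ref{box}, and let $\W^h(r)$ be its energy at the origin. We let $h\to0$ along sequences for which these pairs converge. By Lemma \ref{centre},
\begin{equation}\label{theta}
\lim_{r\to0}\,\lim_{h\to0}\W^h(r)=\Theta .
\end{equation}

\smallskip\noindent\textbf{Step 1: Rescaling.}
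For $h>0$ let $v$ be a limit of $u^h(hx)/h$. Then $v(0)=1$. This will be the gap.

For $h<0$ we have $\W^h(0+)=-\infty$. So there are radii $r_h\to0$ with $\W^h(r_h)=\Theta/2$. This equality and the Lipschitz bound give $|u^h|\le Cr_h$ in $B_{r_h}$. Let $v$ be a limit of $u^h(r_hx)/r_h$. Then $v(0)\le0$, and $v$ has energy $\W(0,1)=\Theta/2$. This will be the neck.

In both cases we get an entire Lipschitz monotone pair $(v,\chi)$, and $\W(0,\infty)\le\Theta$ by \eqref{theta}. The blow-down is not $(0,0)$. For the neck this follows from $\W(0,1)>0$. For the gap we would have $\sup_{B_R}v^+\le o(1)\sup_{B_{2R}}v^+$ as $R\to\infty$, contradicting linear growth. So the blow-down is $U$, and $\W(x_0,\infty)=\Theta$ for every $x_0$.

In particular $v^-=o(r)$, and $|t|\ge cr$ on $\{v<0\}\setminus B_R$ for some large $R$. Comparison with $\max_{\p B_R}v^-+\eta|t|$, for $\eta\to0$, shows that the subharmonic function $v^-$ attains its supremum. Hence it is constant, and $v\ge0$.

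\smallskip\noindent\textbf{Step 2: Blow-ups.}
Let $x_0\ne0$ be a point of $\Gamma=\p\{v>0\}$. Every blow-up at $x_0$ has energy at most $\Theta<1$. If $x_0$ is off the axis, the blow-up depends on two variables, so the components of its positivity set are half-spaces. If $x_0$ is on the axis, the blow-up is axially symmetric and monotone in $t$. Since a line has zero capacity, its positivity set is then empty or a circular cone, and the degree of homogeneity forces this cone to be a half-space. The energy bound excludes two half-spaces, and also the pair $(0,1)$. So the blow-up is $(0,0)$ or a half-plane pair $((x\cdot e)^+,\chi_{\{x\cdot e>0\}})$.

\smallskip\noindent\textbf{Step 3: Regularity for $t\ne0$.}
If $v(s_1,t_1)>0$, then $v>0$ on $\{s\ge s_1,\ |t|\le|t_1|\}$. So near a point $x_0\in\Gamma\cap\{t\ne0\}$, the set $\{v>0\}$ fills a fixed fraction of every small ball centred in its closure. This excludes the blow-up $(0,0)$.

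Together with the $L^1$ convergence of $\chi$, it also shows that the rescalings eventually vanish on $B_1\cap\{x\cdot e<-\eta\}$, for any $\eta>0$. Thus $v$ is flat at $x_0$. It is a viscosity solution near $x_0$, because it has a half-plane blow-up at every nearby free boundary point. By Proposition \ref{app-flat}, $\Gamma\cap\{t\ne0\}$ is analytic and $|\na v|=1$ on it. The gap is positive on $\{t=0\}$, so its regularity is proved.

\smallskip\noindent\textbf{Step 4: The waist of the neck.}
Let $s_0=\max\{s: v(s,0)=0\}<\infty$. Then $v=0$ on $\{s\le s_0\}$, and $\Gamma\cap\{t=0\}=\{s=s_0,\ t=0\}$. Let $x_0$ be a point of this set.

Suppose that the blow-up at $x_0$ is $(0,0)$. Let $r$ be small, and let $|x'-x_0'|<r$ and $|x'|>s_0$. Then $v(x',0)>0$. Also $v(x',r)=0$, since otherwise monotonicity would give $|\{v>0\}\cap B_{3r}(x_0)|\ge cr^n$. Thus $\Gamma\cap\{t>0\}\cap B_{2r}(x_0)$ has area at least $cr^{n-1}$. By Step 3, the measure $\Delta v$ has mass at least $cr^{n-1}$ in $B_{2r}(x_0)$. This contradicts $v=o(|x-x_0|)$.

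If $s_0=0$, the blow-up at the origin has energy at most $\Theta/2$. By Lemma \ref{three} it is $(0,0)$, which we have just excluded. So $s_0>0$, and the blow-up at $x_0$ is a half-plane pair. Since $v=0$ on $\{s\le s_0\}$, the vector $e$ is the outer normal of this cylinder and $v$ is flat at $x_0$. Proposition \ref{app-flat} applies again.

\smallskip\noindent\textbf{Step 5: Asymptotics.}
The argument of Step 3 shows that the free boundaries of $v(Rx)/R$ converge to that of $U$ on annuli. By Proposition \ref{app-flat} the convergence is smooth. Extend $v$ smoothly across $\Gamma$ and consider the equation
\[
v(x-\varphi V)=U+\varphi\,(1-V\cdot\na U).
\]
The derivative in $\varphi$ of the difference of the two sides is close to $-1$ for large $r$. Solving pointwise, we get $v=U[\varphi_v]$ outside a compact set, with $D^l\varphi_v=o(r^{1-l})$.

Multiply $\varphi_v$ by a cut-off function vanishing on a large ball. The result $\varphi$ is small in $X_1$ on the whole cone, and $f=F_U(\varphi)$ is supported in an annulus. By \eqref{quad}, $(L_U+E)\varphi=f$, where $E$ is small both as a map $X_1\to Y_1$ and as a map $X_b\to Y_b$. By Proposition \ref{app-cone}(i), the Neumann series for $(L_U+E)^{-1}f$ is the same in the two spaces. So $\varphi\in X_b$.

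Then $Q_U(\varphi)\in Y_{2b-1}$ by the local form of \eqref{quad}. It vanishes near the origin and $2b-1\le b'$, so $L_U\varphi\in Y_b\cap Y_{b'}$. Proposition \ref{app-cone}(i) and Schauder estimates give \eqref{tail}. \qed

\section{Non-degeneracy of the smoothings}
Let $v$ be the neck or the gap, $\Omega=\{v>0\}$ and $\Gamma=\p\Omega$. We regard symmetric functions as functions on the planar region
\[
\Pi=\{(s,t): s\ge0,\ t\ge0,\ (se_1,t)\in\overline\Omega\}.
\]
By monotonicity, $\Pi$ is homeomorphic to a closed half-plane. Its boundary consists of the half-line $\Sigma=\Pi\cap\{t=0\}$, the curve that generates $\Gamma$ (also denoted by $\Gamma$) and, for the gap, a segment of the axis. Let $p$ be the endpoint of $\Sigma$. Thus $p=(s_0,0)$ for the neck and $p=0$ for the gap.

\begin{lem}\label{nodal}
If $f\in X_b$ is a Jacobi field of $v$ and $f(p)=0$, then $f\equiv0$.
\end{lem}

\begin{proof}
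By \eqref{tail}, $L_v$ differs at infinity from $L_U$ by terms of relative size $r^{-1-\mu}$. So Proposition \ref{app-cone}(i) gives $f=O(r^{-\mu})$. Suppose that $f\not\equiv0$, and let $D$ be a component of $\{f\ne0\}$ in $\Pi$. We claim that $D$ meets both $\Gamma$ and $\Sigma$.

If $D$ misses $\Gamma$, then $|f|\chi_D$ defines a subharmonic function on $\R^n$ which tends to zero at infinity. This is impossible.

Suppose that $D$ misses $\Sigma$. The function $\zeta=-v_t$ is a nonnegative Jacobi field on $\Omega^+=\Omega\cap\{t>0\}$. By the maximum principle and Hopf's lemma, it is positive on $\overline\Omega\cap\{t>0\}$. Let $\xi$ be Lipschitz, with bounded support and $\xi=0$ on $\{t=0\}$. Then
\begin{equation}\label{ground}
\int_{\Omega^+}\zeta^2\,|\na(\xi/\zeta)|^2\le\int_{\Omega^+}|\na\xi|^2+\int_{\Gamma\cap\{t>0\}}v_{\nu\nu}\,\xi^2 .
\end{equation}
Indeed, if $\xi$ vanishes near $\{t=0\}$, testing the equation for $\zeta$ with $\xi^2/\zeta$ gives equality. The general case follows by approximation and Fatou's lemma.

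Take $\xi=\eta f\chi_D$, where $\eta=1$ on $B_R$, $\eta=0$ outside $B_{R^2}$, and $\eta$ is affine in $\log r$ in between. Testing the equation for $f$ with $\eta^2f\chi_D$, we find that the right side of \eqref{ground} equals
\[
\int_{\Omega^+}f^2\chi_D|\na\eta|^2\le\frac C{\log^2R}\int_R^{R^2}r^{-2\mu-2+n-1}\,dr=\frac C{\log R}.
\]
Letting $R\to\infty$, we see that $f\chi_D$ is a nonzero multiple of $\zeta$. But along $\Gamma$ we have $f\to0$ and $\zeta\to\cos\theta_0>0$. The claim is proved.

By the strong maximum principle (for the gap) or Hopf's lemma (for the neck), $f$ takes both signs in every neighbourhood of $p$. It is analytic up to the boundary. So the curve selection lemma gives components $D_+$ of $\{f>0\}$ and $D_-$ of $\{f<0\}$, each containing an arc which ends at $p$.

The interiors of $D_+$ and $D_-$, and the set $\R^2\setminus\Pi$, are three disjoint connected open sets. By the claim, from each of them we can reach by arcs each of the three disjoint connected sets $\{p\}$, $\Sigma\setminus\{p\}$ and $\Gamma\setminus\{p\}$. This produces a planar graph with $K_{3,3}$ as a minor, a contradiction.
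\end{proof}

\begin{prop}\label{nondeg}
The operator $L_v:\{f\in X_b: f(p)=0\}\to Y_b$ is an isomorphism, and the coefficient $A$ in \eqref{tail} is not zero.
\end{prop}

\begin{proof}
Let $d$ and $d'$ be the dimensions of the kernels of $L_v$ in $X_b$ and $X_{b'}$. By Proposition \ref{app-cone}(ii), the indices in these spaces are $d-d'$ and $d'-d$, and the first exceeds the second by $2$. So $d=d'+1$. Lemma \ref{nodal} gives $d\le1$. Hence $d=1$ and $d'=0$. Thus $L_v$ maps $X_b$ onto $Y_b$, and its kernel is spanned by a function which does not vanish at $p$. This proves the first statement.

The function $v-x\cdot\na v$ is the Jacobi field generated by dilations. It is not zero, since $v$ is not homogeneous. Differentiating $\tau v(\cdot/\tau)=U[\tau\varphi_v(\cdot/\tau)]$ at $\tau=1$ gives
\begin{equation}\label{dil}
(v-x\cdot\na v)\circ\Psi=(\varphi_v-r\p_r\varphi_v)\big(1+O(r^{-1-\mu})\big).
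\end{equation}
If $A=0$, this field would belong to $X_{b'}$, contradicting $d'=0$.
\end{proof}

\section{Desingularization of the cylinder}
Let $N=n+k$ with $k\ge1$. We regard $U$ as a function of $(x,z)\in\R^n\times\R^k$, singular along $\{x=0\}$. All functions are symmetric in $x$, and we work in one of two settings.
\begin{itemize}
\item[(I)] All functions are radial in $z$. There is $\ell=1$ \emph{slice}, namely $\{z=e_1\}$.
\item[(II)] $k=1$ and no symmetry in $z$ is imposed. There are $\ell=2$ slices, $\{z=1\}$ and $\{z=-1\}$.
\end{itemize}
A function $w$ of degree one is determined by its values on the slices. There, with $Zw=w-x\cdot\na_xw$, we have
\begin{equation}\label{slice}
\Delta w=\Delta_xw+(k-1-x\cdot\na_x)Zw,\qquad |\na w|^2=|\na_xw|^2+(Zw)^2 .
\end{equation}

For $\delta=(\delta_1,\dots,\delta_\ell)$ we use the weight $\rho=(\delta_i^2+r^2)^{1/2}$ on the $i$th slice. The space $X_a^\delta$ consists of functions of degree one. Its norm is the sum of the $X_a$ norms over the parts $\{r\le2\}$ of the slices and of the $C^{2,\alpha}$ norm over $\Sp^{N-1}\cap\{|x|\ge|z|\}$. The space $Y_a^\delta$ of pairs of degrees $-1$ and $0$ is defined in the same way.

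\subsection{The cylinder}
For $\delta=0$ the domain is $\{U>0\}\subset\R^N$, and we write $L_0$ for the linearized operator. On the unit sphere let $|x|=\sin\vartheta$. Here $\vartheta\in(0,\pi/2]$ in (I), while $z=\cos\vartheta$ and $\vartheta\in(0,\pi)$ in (II). The function $f(\vartheta)\psi_j(\theta)$ extends to a Jacobi field of degree one if
\begin{equation}\label{ode}
f''+\big((n-1)\cot\vartheta-(k-1)\tan\vartheta\big)f'+\Big(N-1-\frac{\lambda_j}{\sin^2\vartheta}\Big)f=0 .
\end{equation}
In (I) we also require $f$ to be smooth and even at $\pi/2$.

Let $\mathcal J$ be the space of these fields for $j=1$. It has dimension $\ell$. By the Frobenius method, each $J\in\mathcal J$ satisfies
\[
J=\Re(a_ir^{\gamma_*})\psi_1+O(r^{2-\mu})\qquad\text{as $r\to0$ on the $i$th slice},
\]
and every $a_i\in\mathbb C$ is nonzero unless $J=0$. Let $\mathcal A\subset\mathbb C^\ell$ be the real $\ell$-dimensional space of the vectors $(a_i)$ obtained in this way.

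Choose a basis $J_1,\dots,J_\ell$ of $\mathcal J$, and a nonzero cut-off function $\xi(\vartheta)\ge0$ supported in $\{|x|>2|z|\}$. Let $E_i$ be the pair which equals $(\xi J_i,0)$ on the unit sphere. For $c\in\R^\ell$ write $c\cdot E=\sum c_iE_i$.

\begin{lem}\label{outer}
The Jacobi fields in $X^0_{b'}$ are the elements of $\mathcal J$. The map $(\varphi,c)\mapsto L_0\varphi-c\cdot E$ is an isomorphism from $X_b^0\times\R^\ell$ onto $Y_b^0$.
\end{lem}

\begin{proof}
Expand a Jacobi field in $X^0_{b'}$ as $\sum f_j(\vartheta)\psi_j(\theta)$. Let $j\ge2$. Since $b'>1-n$, Lemma \ref{spec} gives $f_j=o(\sin\vartheta)$ at the singular set. The function $\sin\vartheta$ solves \eqref{ode} with $n-1$ in place of $\lambda_j$, and $\lambda_j>n-1$. So the maximum principle applies to $f_j/\sin\vartheta$ and gives $f_j=0$.

Thus the kernel is $\mathcal J$ in $X^0_{b'}$, and is trivial in $X^0_b$. By \eqref{slice}, the origin of each slice is a conical point for $L_0$, with model $L_U$. By Proposition \ref{app-cone}(ii), the range of $L_0$ in $Y_b^0$ is the annihilator of $\mathcal J$. The $E_i$ span a complement of it, because the matrix $\int\xi J_iJ_j$ is positive definite.
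\end{proof}

Fix a smooth function $\eta(r)$, equal to $1$ for $r\le\frac12$ and to $0$ for $r\ge\frac34$. For $a\in\mathbb C^\ell$ let $\Phi_a$ equal $\eta\Re(a_ir^{\gamma_*})\psi_1$ on the $i$th slice. By \eqref{slice}, $L_0\Phi_a\in Y_b^0$. So there are unique $\varphi\in X_b^0$ and $Ta\in\R^\ell$ with
\begin{equation}\label{defT}
L_0(\Phi_a+\varphi)=Ta\cdot E .
\end{equation}
The map $T:\mathbb C^\ell\to\R^\ell$ is real linear, and its kernel is $\mathcal A$ by Lemma \ref{outer}. Hence it is onto.

\subsection{The approximate solution}
For each slice choose $v_i$ to be the neck or the gap, and denote its data by $\varphi_i$, $A_i$ and $p_i$. Let the $\delta_i>0$ be small. In (II) we keep $\delta_2/\delta_1$ in a fixed compact subset of $(0,\infty)$. On the $i$th slice put
\[
w_\delta=\delta_iv_i(x/\delta_i)\ \text{ for }r\le\tfrac13,\qquad
w_\delta=U\big[\eta\,\delta_i\varphi_i(\cdot/\delta_i)\big]\ \text{ for }r\ge C\delta_i .
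\]
The two definitions agree on the overlap, and $w_\delta=U$ for $r\ge1$. Extend $w_\delta$ with degree one. The spaces $X_a^\delta$ and $Y_a^\delta$ are taken over its positivity set, and we abbreviate $F_{w_\delta},L_{w_\delta},Q_{w_\delta}$ to $F_\delta,L_\delta,Q_\delta$.

For $r\le\frac13$, \eqref{tail} and \eqref{dil} give
\begin{equation}\label{Zw}
|D^lZw_\delta|\le C_l\,\delta_i^{1+\mu}\rho^{-\mu-l}\le C_l\,\rho^{1-l}.
\end{equation}
For $r\ge\frac14$ the deformation of $U$ is $O(\delta_i^{1+\mu})$ with all derivatives. By \eqref{slice}, therefore,
\begin{equation}\label{error}
\|F_\delta(0)\|_{Y_b^\delta}\le C\delta_1^{1+\mu}.
\end{equation}

Let $\dot X_b^\delta$ consist of the functions in $X_b^\delta$ which vanish at the point $\delta_ip_i$ of each slice.

\begin{lem}\label{inverse}
For small $\delta$, the map $(\varphi,c)\mapsto L_\delta\varphi-c\cdot E$ is an isomorphism from $\dot X_b^\delta\times\R^\ell$ onto $Y_b^\delta$. Its inverse is bounded uniformly in $\delta$.
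\end{lem}

\begin{proof}
On $\{r\le\delta_i^{1/3}\}$, by \eqref{lin}, \eqref{slice} and \eqref{Zw}, $L_\delta$ differs from the Jacobi operator of $\delta_iv_i(\cdot/\delta_i)$ by an operator of norm $O(\delta_i^{2/3})$. On $\{r\ge\delta_i^{2/3}\}$ we identify the domain with $\{U>0\}$ through the deformation that defines $w_\delta$. There $L_\delta$ differs from $L_0$ by an operator of norm $o(1)$, by \eqref{tail}.

Given $f\in Y_b^\delta$, write $f=f_0+\sum_{i\ge1}f_i$, with the norms of all terms bounded by $C\|f\|$. We take $f_i$ supported in the part $\{r\le2\delta_i^{1/2}\}$ of the $i$th slice, and $f_0$ vanishing where $r\le\delta_i^{1/2}$.

Let $\xi_i$ solve the Jacobi equation of $\delta_iv_i(\cdot/\delta_i)$ with right side $f_i$ and $\xi_i(\delta_ip_i)=0$. The norms of $X_b$ and $Y_b$ scale by the same factor, so Proposition \ref{nondeg} gives $\|\xi_i\|\le C\|f\|$. By Lemma \ref{outer} we can solve $L_0\xi_0-c\cdot E=f_0$ with $\|\xi_0\|+|c|\le C\|f\|$.

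Let $\eta_i$ pass from $1$ to $0$ between the radii $2\delta_i^{1/2}$ and $\delta_i^{1/3}$. Let $\eta_0$ pass from $0$ to $1$ between $\delta_i^{2/3}$ and $\frac12\delta_i^{1/2}$ on each slice. We choose them as slowly varying functions of $\log r$, so that $|r^lD^l\eta_i|\le C_l/|\log\delta_1|$ for $l\ge1$ and $i\ge0$. Then $\varphi=\sum_{i\ge0}\eta_i\xi_i$ belongs to $\dot X_b^\delta$, and
\[
\|L_\delta\varphi-c\cdot E-f\|_{Y_b^\delta}\le o(1)\|f\|_{Y_b^\delta}.
\]
A Neumann series now gives a uniformly bounded right inverse.

The operator $L_\delta$ is an oblique derivative problem on a compact smooth link, so it has index zero, also on invariant functions. We have imposed $\ell$ conditions and added $\ell$ unknowns. Hence our map has index zero, and it is injective.
\end{proof}

\subsection{Reduction to finite dimensions}

\begin{prop}\label{glue}
For small $\delta$ there is a continuous function $c(\delta)\in\R^\ell$ satisfying
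\begin{equation}\label{reduced}
c(\delta)=T\big(A_1\delta_1^{1-\gamma_*},\dots,A_\ell\delta_\ell^{1-\gamma_*}\big)+o(\delta_1^{1+\mu}),
\end{equation}
with the following property. If $c(\delta)=0$, then there is a regular cone $u_\delta$ whose link is ambient isotopic to that of $w_\delta$. Along any sequence of zeros with $\delta\to0$ we have $u_\delta\to U$, and the maximal curvature of the boundary of the link tends to infinity.
\end{prop}

\begin{proof}
We solve $F_\delta(\varphi)=c\cdot E$, that is,
\[
L_\delta\varphi-c\cdot E=-F_\delta(0)-Q_\delta(\varphi),
\]
in the ball of radius $K\delta_1^{1+\mu}$ in $\dot X_b^\delta\times\R^\ell$. In this ball
\begin{equation}\label{small}
\|\varphi\|_{X_1^\delta}\le C\delta_1^{b-1}\|\varphi\|_{X_b^\delta}\le CK\delta_1^{1/4}.
\end{equation}
Take $K$ large and then $\delta$ small. By \eqref{quad}, \eqref{error} and Lemma \ref{inverse}, the contraction principle gives a unique solution $(\varphi_\delta,c(\delta))$, and the linearization at this solution is invertible. Locally in $\delta$ the links can be identified by a smooth family of equivariant diffeomorphisms. So the implicit function theorem shows that $c(\delta)$ is continuous.

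To prove \eqref{reduced}, take any sequence $\delta\to0$. Along a subsequence,
\[
\delta_1^{-1-\mu}A_i\delta_i^{1-\gamma_*}\to a_i,\qquad
\delta_1^{-1-\mu}c(\delta)\to c_\infty,\qquad
\delta_1^{-1-\mu}\varphi_\delta\to\varphi\in X_b^0,
\]
the last in $C^2_{loc}$ away from $\{x=0\}$. By \eqref{tail}, the deformation that defines $w_\delta$, divided by $\delta_1^{1+\mu}$, converges there to $\Phi_a$. Dividing $F_\delta(\varphi_\delta)=c(\delta)\cdot E$ by $\delta_1^{1+\mu}$, we obtain in the limit $L_0(\Phi_a+\varphi)=c_\infty\cdot E$. By \eqref{defT}, $c_\infty=Ta$. This proves \eqref{reduced}.

Suppose now that $c(\delta)=0$, and let $u_\delta=w_\delta[\varphi_\delta]$, extended by zero. By \eqref{small}, the map $\Psi$ extends to a homogeneous diffeomorphism of $\R^N\setminus\{0\}$ which is $C^1$ close to the identity. The function $w_\delta$ is bounded below by a fixed multiple of the distance to its free boundary. The difference $u_\delta\circ\Psi-w_\delta$ vanishes on that boundary and has gradient $O(\delta_1^{1/4})$. Hence $u_\delta>0$ in $\Psi(\{w_\delta>0\})$.

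So $u_\delta$ is a $C^{2,\alpha}$ solution of \eqref{bern} away from the origin, and its free boundary is analytic there by \cite{KN}. Since it is Lipschitz, a cut-off at the origin shows that it is stationary in $\R^N$. Clearly $u_\delta\to U$. Finally, by \eqref{small}, the free boundary in the $i$th slice, dilated by $1/\delta_i$, converges in $C^2_{loc}$ to that of $v_i$, which is not flat. This gives the statement about curvature.
\end{proof}

In particular, any sequence of zeros of $c$ tending to $0$ gives infinitely many pairwise non-congruent cones. To identify their links we use an elementary fact.

\begin{lem}\label{ball}
Let $K\subset\R^{d_1}\times\R^{d_2}$ be a smooth compact domain, invariant under $O(d_1)$, and also under $O(d_2)$ if $d_2\ge2$. If its section by the plane $\R e_1\times\R e_1$ is a closed disk, then $K$ is diffeomorphic to a closed ball.
\end{lem}

\begin{proof}
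Normalize the Riemann map onto the section so that it commutes with the reflections coming from the group and preserves the directions of the axes. It is a diffeomorphism up to the boundary. By Whitney's theorem on even functions, it has the form $(y_1f_1(y_1^2,y_2),f_2(y_1^2,y_2))$ if $d_2=1$, and $(y_1f_1(y_1^2,y_2^2),y_2f_2(y_1^2,y_2^2))$ otherwise, with $f_1,f_2$ smooth. The same holds for its inverse. Reading $y_i$ as a vector in $\R^{d_i}$ and $y_i^2$ as $|y_i|^2$, we get mutually inverse smooth maps between the closed unit ball and $K$.
\end{proof}

We shall apply it to sections by the great sphere
\[
\mathcal S=\{(se_1,t,ye_1): s,t,y\in\R,\ s^2+t^2+y^2=1\}.
\]
The zero set of $U$ in $\mathcal S$ consists of the two lunes $\{\pm t\ge|s|\tan\theta_0\}$, which touch at the poles $y=\pm1$. The zero set of $w_\delta$ is obtained by modifying them near the poles. By the monotonicity of the models, a neck joins the two lunes by a single strip, and a gap rounds off their corners and separates them.

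\section{Proof of Theorem A}
Let $n=N-1$ and work in setting (II). Let $v_1$ be the neck and $v_2$ the gap.

The map $J\mapsto a_1$ is an isomorphism of $\mathcal J$ onto $\mathbb C$. So $\mathcal A=\{(a,Sa):a\in\mathbb C\}$ for a real linear map $S$, and
\[
T(a_1,a_2)=T_0(a_2-Sa_1)
\]
with $T_0:\mathbb C\to\R^2$ invertible. Equation \eqref{ode} has one solution which is even about $\pi/2$ and one which is odd. Hence $S$ has the eigenvalues $1$ and $-1$, and it reverses orientation.

For $\tau\in\R^2$ put
\[
H(\tau)=A_2e^{(1-\gamma_*)\tau_2}-S\big(A_1e^{(1-\gamma_*)\tau_1}\big),\qquad 1-\gamma_*=1+\mu-i\omega .
\]
By Proposition \ref{nondeg}, $A_1$ and $A_2$ are nonzero. So the zeros of $H$ are the intersections of two spirals which turn in opposite directions. We show that such an intersection persists under perturbation.

The closed curve $\tau_1\mapsto S(A_1e^{-i\omega\tau_1})$ winds once around the origin in the positive direction. It therefore equals $A_2\exp(i\omega\tau_1+q(\tau_1))$, where $q$ is a continuous periodic complex function. Thus
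\begin{gather*}
H(\tau)=S\big(A_1e^{(1-\gamma_*)\tau_1}\big)\,\big(e^{G(\tau)}-1\big),\\
G(\tau)=(1+\mu)(\tau_2-\tau_1)-i\omega(\tau_1+\tau_2)-q(\tau_1).
\end{gather*}
The map $G:\R^2\to\mathbb C$ is a bounded perturbation of a linear isomorphism. Hence $O=\{|G|<1\}$ is bounded and $\deg(G,O,0)=\pm1$. On $\overline O$, the map $H$ is the product of $G$ and a nonvanishing function which has a continuous logarithm. So $H\ne0$ on $\p O$, and $\deg(H,O,0)=\pm1$.

For a large integer $j$ set $\delta_i=e^{\tau_i-2\pi j/\omega}$. By \eqref{reduced},
\[
e^{2\pi j(1+\mu)/\omega}\,c(\delta)\to T_0H(\tau)\qquad\text{uniformly on }\overline O\text{ as }j\to\infty .
\]
So for every large $j$ there is $\tau\in O$ with $c(\delta)=0$. Proposition \ref{glue} gives infinitely many pairwise non-congruent regular cones.

In $\mathcal S$, the two lunes have been joined at one pole and separated at the other. So the zero set of $w_\delta$ in $\mathcal S$ is a closed disk, and so is the closure of its complement. The circle $\{x'=0\}$ is fixed by $O(n-1)$ and meets the interiors of both disks. Project stereographically from a point of this circle in either one, and apply Lemma \ref{ball} with $d_1=n-1$ and $d_2=1$. It follows that both the link and $\{g=0\}$ are diffeomorphic to closed balls.

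By the disk theorem \cite{Pa}, some diffeomorphism of $\Sp^{N-1}$ maps a hemisphere onto the link. Its extension of degree one is a bi-Lipschitz homeomorphism of $\R^N$. For $N\ge8$, take a cone in $\R^7$, extend it constantly in $N-7$ further variables, and take the product of this homeomorphism with the identity. \qed

\section{Proof of Theorems B and C}
Work in setting (I), with $k=N-n$. Now $Ta=\Re(\kappa a)$ for some $\kappa\in\mathbb C\setminus\{0\}$, and \eqref{reduced} becomes
\[
\delta^{-1-\mu}c(\delta)=\Re\big(\kappa A\,e^{-i\omega\log\delta}\big)+o(1).
\]
Since $A\ne0$, the continuous function $c$ changes sign infinitely often as $\delta\to0$. So each of the two models yields infinitely many pairwise non-congruent regular cones.

For Theorem B take $n=3$ and the gap. The lunes are separated at both poles, so the zero set of $w_\delta$ in $\mathcal S$ consists of two closed disks, one in each open hemisphere $\{\pm t>0\}$. Project centrally onto $\{t=\pm1\}$ and apply Lemma \ref{ball} with $d_1=n-1$ and $d_2=k$. The zero set in $\Sp^{N-1}$ is then the union of two disjoint smooth closed balls. By the disk theorem, the link is diffeomorphic to $\Sp^{N-2}\times[0,1]$.

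For Theorem C take the neck. The lunes are joined at both poles, and the link avoids $\{x'=0\}$. It is therefore diffeomorphic to $\Sp^{n-2}\times K$, where $K\subset\R\times\R^k$ is the closure of $\{(t,z): w_\delta(e_1,t,z)>0\}$. The planar section of $K$ is the central projection of a closed disk in $\mathcal S\cap\{s>0\}$. By Lemma \ref{ball}, $K$ is a closed ball of dimension $k+1=N-n+1$. \qed

\section{Appendix}
We collect the known results used above. The first is due to Caffarelli \cite{C95} and to Caffarelli, Lederman and Wolanski \cite{CLW}; see also \cite[Appendix]{K}.

\begin{prop}\label{app-lip}
Let $0<\e\le1$ and $0\le\kappa\le1$. If $\Delta u=\kappa\beta_\e(u)$ and $|u|\le K$ in $B_1$, then $|\na u|\le C(n,K,\|\beta\|_\infty)$ in $B_{1/2}$.

If solutions of \eqref{pde} converge locally uniformly to $u$ as $\e\to0$, then their gradients converge in $L^2_{loc}$. The limit is subharmonic, and is harmonic in $\{u\ne0\}$. If also $\mathcal B(u_\e/\e)\to\chi$ in $L^1_{loc}$, then for all smooth compactly supported vector fields $\xi$,
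\begin{equation}\label{domvar}
\int(|\na u|^2+\chi)\operatorname{div}\xi-2\na u\cdot D\xi\,\na u=0 .
\end{equation}
\end{prop}

Weiss's formula \cite{W} follows from \eqref{domvar} and $u\Delta u=0$. It does not require $u(x_0)=0$.

\begin{prop}\label{app-weiss}
For a limit pair, the function
\[
\W(x_0,r)=\frac1{|B_r|}\Big(\int_{B_r(x_0)}(|\na u|^2+\chi)-\frac1r\int_{\p B_r(x_0)}u^2\Big)
\]
is continuous and nondecreasing in $r$. If it is constant, then $u$ is homogeneous of degree one about $x_0$.
\end{prop}

Let $v\ge0$ be continuous, and harmonic where it is positive. It is a \emph{viscosity solution} of \eqref{bern} if the following holds. Whenever $f$ is smooth, $\na f\neq0$, and $f^+$ touches $v$ from below (above) at a free boundary point, we have $|\na f|\le1$ (respectively $\ge1$) at that point. The next statement combines \cite[Theorem 1.1]{DS} and \cite{KN}.

\begin{prop}\label{app-flat}
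There is $\eta(n)>0$ with the following property. If a viscosity solution satisfies $(x\cdot e-\eta)^+\le v\le(x\cdot e+\eta)^+$ in $B_1$ for a unit vector $e$, then its free boundary in $B_{1/2}$ is an analytic graph. Moreover, $v$ is analytic up to it, with universal bounds on the derivatives of each order.
\end{prop}

Finally, we state the theory of elliptic problems on cones \cite{Ko,MP,LM} in the form that it takes by Lemma \ref{spec}.

\begin{prop}\label{app-cone}
Let $a,a'\in[1-n,1]\setminus\{-\mu\}$.
\begin{itemize}
\item[(i)] On the cone $\{U>0\}\subset\R^n$, the operator $L_U:X_a\to Y_a$ is an isomorphism. For data in $Y_a\cap Y_{a'}$, the two solutions coincide if $a$ and $a'$ are on the same side of $-\mu$. Otherwise they differ by $\Re(Ar^{\gamma_*})\psi_1$ for some $A\in\mathbb C$.
\item[(ii)] Let $L$ be a formally self-adjoint elliptic Robin problem on a smooth domain which is compact apart from finitely many conical ends or points. Suppose that at each of them $L$ converges to $L_U$ at a power rate. Then $L:X_a\to Y_a$ is Fredholm. Its range consists of the pairs $(f,h)$ with $\int fJ+\int_\p hJ=0$ for all $J$ in the kernel of $L$ in $X_{2-n-a}$. When $a$ crosses $-\mu$ in the direction that enlarges the space, the index increases by $2$ for each end or point.
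\end{itemize}
\end{prop}

\begin{thebibliography}{LWW}

\bibitem[AC]{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[C87]{C87} L. A. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries, I}, Rev. Mat. Iberoamericana 3 (1987).

\bibitem[C95]{C95} L. A. Caffarelli, \emph{Uniform Lipschitz regularity of a singular perturbation problem}, Differential Integral Equations 8 (1995).

\bibitem[CJK]{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

\bibitem[CLW]{CLW} L. A. Caffarelli, C. Lederman, N. Wolanski, \emph{Uniform estimates and limits for a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997).

\bibitem[Ch]{Odd} \emph{Chern's spherical Bernstein problem in odd dimensions}, preprint, arXiv:2612.11652.

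\bibitem[CRS]{CRS} C. Collot, P. Rapha\"el, J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. 260 (2019).

\bibitem[DS]{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem[DJ]{DJ} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

\bibitem[DJS]{DJS} D. De Silva, D. Jerison, H. Shahgholian, \emph{Inhomogeneous global minimizers to the one-phase free boundary problem}, Comm. Partial Differential Equations 47 (2022).

\bibitem[ERZ]{ERZ} M. Engelstein, D. Restrepo, Z. Zhao, \emph{On the asymptotic properties of solutions to one-phase free boundary problems}, arXiv:2511.08393.

\bibitem[EM]{EM} J. M. Espinar, L. Mazet, \emph{Characterization of $f$-extremal disks}, J. Differential Equations 266 (2019).

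\bibitem[FMW]{FMW} M. M. Fall, I. A. Minlend, T. Weth, \emph{The Schiffer problem on the cylinder and on the $2$-sphere}, preprint (2023).

\bibitem[FR]{FR} X. Fern\'andez-Real, \emph{Overview and recent progress on the classical Bernoulli free boundary problem}, arXiv:2611.26636.

\bibitem[FTZ]{FTZ} B. Firester, R. Tsiamis, Z. Zhao, \emph{Singularity models for the Bernoulli free boundary problem from isoparametric hypersurfaces}, arXiv:2609.31617.

\bibitem[FL]{FL} R. L. Frank, E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem[HKM]{HKM} C. Hines, J. Kolesar, P. McGrath, \emph{New homogeneous solutions for the one-phase free boundary problem}, preprint (2025).

\bibitem[Ho]{Ho} G. Hong, \emph{The singular homogeneous solutions to one phase free boundary problem}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[Hs]{Hs} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem}, I, Ann. of Math. 118 (1983); II, Invent. Math. 74 (1983).

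\bibitem[K]{K} A. L. Karakhanyan, \emph{Capillary surfaces arising in singular perturbation problems}, Anal. PDE 13 (2020).

\bibitem[KN]{KN} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem[Ko]{Ko} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. 16 (1967).

\bibitem[LWW]{LWW} Y. Liu, K. Wang, J. Wei, \emph{On smooth solutions to one phase-free boundary problem in $\R^n$}, Int. Math. Res. Not. (2021).

\bibitem[LM]{LM} R. B. Lockhart, R. C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem[MP]{MP} V. G. Maz'ya, B. A. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978).

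\bibitem[Ni]{Ni} J. C. C. Nitsche, \emph{Stationary partitioning of convex bodies}, Arch. Rational Mech. Anal. 89 (1985).

\bibitem[Pa]{Pa} R. S. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem[PZ]{PZ} D. Parise, J. J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem[RSW]{RSW} D. Ruiz, P. Sicbaldi, J. Wu, \emph{Overdetermined elliptic problems in nontrivial contractible domains of the sphere}, arXiv:2210.10826.

\bibitem[To]{To} P. Tomter, \emph{The spherical Bernstein problem in even dimensions and related problems}, Acta Math. 158 (1987).

\bibitem[W]{W} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003).

\end{thebibliography}

\end{document}
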